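\documentclass{amsart}
\usepackage{amssymb}
\usepackage{amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\p}{\partial}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\Th}{\Theta}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}

\begin{document}
\title[The energy-critical Skyrme model]{Blow-up and large data global regularity for the energy-critical equivariant Skyrme model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the equivariant Skyrme model in $4+1$ dimensions develops singularities from smooth data. For data of degree $n$ that are constant outside a ball and have less energy than $|n|+2$ instantons, the solution is globally regular if and only if $n=0$. The energy bound is sharp in degree zero.
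\end{abstract}

\maketitle

\section{Introduction}

\subsection{The problem and the main result}

Skyrme \cite{S} added a quartic term to the nonlinear $\sigma$ model in order to keep topologically nontrivial fields from shrinking to a point. For maps $U:\R^{d+1}\to\mathbb S^d$, with pullback metric $\gamma_{\mu\nu}=\p_\mu U\cdot\p_\nu U$, the resulting action is
\[
\int_{\R^{d+1}}\left\{\frac12\gamma^\mu_\mu+\frac{\alpha^2}{4}\left(\gamma^\mu_\mu\gamma^\nu_\nu-\gamma^{\mu\nu}\gamma_{\mu\nu}\right)\right\}dx\,dt.
\]
Under the equivariant ansatz $U(t,r,\omega)=(u(t,r),\omega)$, smooth data lead to global smooth solutions if $d=2$ or $d=3$, while singularities can form if $d=5$. This article treats the dimension in between, $d=4$, in which the quartic part of the energy is scale invariant.

We choose the unit of length so that $\alpha^2=1/3$. The Euler-Lagrange equation is then
\begin{equation}
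(r^2+\sin^2u)(u_{tt}-u_{rr})-\Big(3r+\frac{\sin^2u}{r}\Big)u_r+\frac{\sin2u}{2}\Big(3+u_t^2-u_r^2+\frac{2\sin^2u}{r^2}\Big)=0,
\label{main}
\end{equation}
and it conserves the energy
\begin{equation*}
E=\int_0^\infty e\,dr,\qquad e=\frac r2\left\{(r^2+\sin^2u)(u_t^2+u_r^2)+3\sin^2u+\frac{\sin^4u}{r^2}\right\}.
\end{equation*}
We call a pair $(u_0,u_1)$ \textit{admissible of degree} $n\in\Z$ if $u_0$ and $u_1$ extend to smooth odd functions on $\R$ and $(u_0,u_1)=(n\pi,0)$ for large $r$. Such data have a unique maximal smooth solution, which is admissible of degree $n$ at each time. The word \textit{solution} always refers to this object, and $T\in(0,\infty]$ denotes its forward lifespan. If $T<\infty$, then $u_r$ is unbounded as $t\to T$ (see Section \ref{s-pre}), and we say that $u$ \textit{blows up}.

The natural unit of energy is
\[
E_*=\int_0^\pi\sin^3y\,dy=\frac43,
\]
which is the quartic energy of the \textit{instanton} $2\arctan r$. The infimum of $E$ over admissible data of degree $n$ equals $|n|E_*$. Our main result is as follows.

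\begin{theorem}
Let $u$ be a solution to \eqref{main} of degree $n$, with
\[
E<(|n|+2)E_*.
\]
\begin{enumerate}
\item[(i)] If $n\neq0$, then $u$ blows up in finite time, in both time directions.
\item[(ii)] If $n=0$, then $u$ is global and its energy in any fixed ball tends to zero as $t\to\pm\infty$.
\end{enumerate}
Moreover, the bound in \textup{(ii)} cannot be raised:
\begin{enumerate}
\item[(iii)] For every $\epsilon>0$, there is a solution of degree zero with $E<2E_*+\epsilon$ which blows up in finite time.
\end{enumerate}
\label{main-th}
\end{theorem}

\begin{remark}
Part \textup{(i)} asks nothing of the shape or the velocity of the data. It has no analogue for critical wave maps into $\mathbb S^2$ or for the critical Yang-Mills equation, since these have topologically nontrivial static solutions. We do not know whether the energy bound in \textup{(i)} can be dropped, and we do not determine the blow-up rate.
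\end{remark}

\subsection{Previous works and their relation to the main result}

For $d=3$, large data global regularity is due to Li \cite{Li}, and Geba and Grillakis \cite{GG} streamlined the proof and lowered the regularity of the data. Their key idea is to replace $u$ by the arclength of the $r$-dependent metric appearing in the kinetic energy, which removes all derivatives from the nonlinearity. This idea also handles $d=2$, as shown by Creek \cite{C} and by Geba and Grillakis \cite{GG2}. Jeong \cite{J} recently used it to prove that every finite energy solution for $d=3$ scatters to a skyrmion. He observed that the new unknown interpolates between wave maps and the Yang-Mills equation, whose link with the quartic term was known to physicists \cite{BCT}.

For $d=5$, Chen, McNulty, and Sch\"orkhuber \cite{CMS} proved stable self-similar blow-up for the purely quartic model, and McNulty \cite{M} extended it to the full model. The latter paper records as an open question whether regularity already fails for $d=4$. Theorem \ref{main-th} answers this question. We know of no earlier large data result for \eqref{main}. The static quartic model on $\R^4$ was studied by Speight \cite{Sp}.

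The closest results for other equations concern critical equivariant wave maps and Yang-Mills fields. Blow-up for specially prepared data was obtained by Rodnianski and Sterbenz \cite{RS}, Krieger, Schlag, and Tataru \cite{KST}, and Rapha\"el and Rodnianski \cite{RR}. Thresholds at twice and three times the ground state energy appear in the work of C\^ote, Kenig, Lawrie, and Schlag \cite{CKLS}.

We use the transformation of \cite{Li,GG} to produce singularities. It turns \eqref{main} into a perturbation of a Yang-Mills type equation, and the perturbation pushes an instanton of size $\la$ inward, formally by $\ddot\la=-3\la|\log\la|$. The main task is to show that radiation cannot counteract this force forever. For this we combine the factorization of the linearized operator used in \cite{RS,RR} with the $r$-weighted multiplier of Dafermos and Rodnianski \cite{DR}, and we arrive at a Riccati inequality that holds for any number of instantons. Our bubbling argument follows Struwe \cite{St} and Jia and Kenig \cite{JK}. To rule out energy lingering at unit scale, we use an elementary rigidity argument in place of the channels of energy employed in \cite{J}.

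\subsection{Plan of the paper}

Section \ref{s-pre} introduces the new unknowns and reduces parts (i) and (ii) to two theorems. Section \ref{s-tool} fixes notation and collects the tools, and Section \ref{s-en} draws the consequences of energy conservation. Sections \ref{s-away} and \ref{s-near} prove the first of the two theorems, on the quantization of trapped energy. Sections \ref{s-weight} and \ref{s-final} prove the second one, on collapse, and conclude parts (i) and (ii). The appendix constructs the data needed for part (iii).

\section{Preliminaries}\label{s-pre}

\subsection{The auxiliary functions $W$ and $\Phi$}

Following \cite{Li,GG}, we set
\begin{equation*}
a=a(r,u)=(r^2+\sin^2u)^{1/2},\qquad W=\int_0^ua(r,y)\,dy,\qquad\Phi=\frac W{r^2}.
\end{equation*}
Under an integral in $y$, the letter $a$ stands for $a(r,y)$. We have
\begin{equation}
W_t=au_t,\qquad W_r=au_r+\int_0^u\frac ra\,dy,
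\label{dW}
\end{equation}
and
\[
W_{tt}-W_{rr}=a(u_{tt}-u_{rr})+\frac{\sin2u}{2a}(u_t^2-u_r^2)-\frac{2r}au_r-\int_0^u\frac{\sin^2y}{a^3}\,dy.
\]
Write $\Delta=\p_{rr}+r^{-1}\p_r$. Since $2r+a^2/r=3r+\sin^2u/r$, equation \eqref{main} is equivalent to
\begin{equation}
\begin{gathered}
W_{tt}-\Delta W+N(r,W)=0,\\
N=\frac{\sin2u}2\Big(\frac{2a}{r^2}+\frac1a\Big)+\int_0^u\Big(\frac{\sin^2y}{a^3}+\frac1a\Big)dy.
\end{gathered}
\label{eq-W}
\end{equation}
Using $\p_W=a^{-1}\p_u$, we find the formula on which the paper rests:
\begin{equation}
N_W=\frac{4-S}{r^2},\qquad S=6\sin^2u-\frac{r^2\sin^4u}{a^4}\in[0,6\sin^2u].
\label{NW}
\end{equation}

Regarded as a radial function on $\R^6$, $\Phi$ therefore solves
\begin{equation}
\Box_{6+1}\Phi=F(x,\Phi),\qquad F(x,0)=0,\qquad F_\Phi=6\sigma^2-\frac{\sigma^4}{(1+\sigma^2)^2},
\label{eq-Phi}
\end{equation}
where $\sigma=\sin u/r$. With $v=u/r$ we have $\Phi=\int_0^v(1+r^{-2}\sin^2(ry))^{1/2}dy$, so $v$ and $F$ are smooth functions of $(x,\Phi)\in\R^6\times\R$. The classical theory of semilinear wave equations (e.g., \cite{SS}) now gives local existence, uniqueness, and finite speed of propagation. It also shows that the solution continues for as long as $\Phi$ is bounded. As $|v|\le|\Phi|\le|v|+v^2$, we obtain the criterion
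\begin{equation}
T<\infty\quad\Longrightarrow\quad\sup_{0\le t<T,\ r>0}\frac{|u(t,r)|}r=\infty.
\label{cont}
\end{equation}

\subsection{Towers of instantons and the main reductions}

The constant solution $u=m\pi$ corresponds to $W=m\Th$, where
\[
\Th(r)=\int_0^\pi a(r,y)\,dy.
\]
Let $Q(y)=y^2/(1+y^2)$, which is $(1-\cos u)/2$ for $u=2\arctan y$. Given an admissible pair of degree $n\ge1$ and scales $0<\la_1<\dots<\la_n$, we write
\[
Q_j=Q(r/\la_j),\qquad q=\sum_{j=1}^nQ_j,\qquad g=W-\Th q,\qquad p=W_t.
\]
We say that the pair is \textit{$\delta$-close to a tower} if the scales can be chosen so that
\begin{equation}
\la_n+\sum_{j<n}\frac{\la_j}{\la_{j+1}}+\sup_{r>0}\frac{|g|}\Th+\int_0^1(p^2+g_r^2)\,r\,dr\le\delta.
\label{close}
\end{equation}

Let $E(t;r_1,r_2)=\int_{r_1}^{r_2}e(t,r)\,dr$. Parts (i) and (ii) of Theorem \ref{main-th} will follow from the next two results. The first one holds at any energy.

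\begin{theorem}
Let $u$ be a solution of degree $n$.
\begin{enumerate}
\item[(a)] If $T=\infty$ and $t_k\to\infty$, then there are integers $m_\pm\ge0$ with $m_+-m_-=n$ such that, along a subsequence, $E(t_k;0,R)\to(m_++m_-)E_*$ for every $R>0$.
\item[(b)] If $T<\infty$, then there are times $s_k\to T$ and integers $m_\pm\ge0$, not both zero, such that
\[
E(s_k;0,T-s_k)\to(m_++m_-)E_*,\qquad u(s_k,T-s_k)\to(m_+-m_-)\pi.
\]
\end{enumerate}
\label{th-quant}
\end{theorem}

\begin{theorem}
For each $n\ge1$ there is $\delta_0>0$ with the following property. If a solution of degree $n$ with $E\le(n+2)E_*$ is $\delta_0$-close to a tower at every time in some interval $[t_0,T)$, then $T<\infty$.
\label{th-collapse}
\end{theorem}

\section{Notation and analytic tools}\label{s-tool}

\subsection{Conventions}

The constants implicit in $\lesssim$, $\sim$, and $O(\cdot)$ may depend on $n$ and on an upper bound for $E$. In Sections \ref{s-away} and \ref{s-near} they may also depend on the solution. We put
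\[
D=r\p_r,\qquad\langle h_1,h_2\rangle=\int_0^\infty h_1h_2\,\frac{dr}r,\qquad\|h\|^2=\langle h,h\rangle,
\]
\[
\ell(r)=\log(3+1/r),\qquad\kappa(r)=\min\{1,r^2\ell(r)\}.
\]
Let $f$ be the $1$-periodic function equal to $4\phi(1-\phi)$ on $[0,1]$. It is Lipschitz, and it lies between $2\operatorname{dist}(\phi,\Z)$ and $4\operatorname{dist}(\phi,\Z)$. We also define
\[
G_0(\phi)=\int_0^\phi(4-6f)=\frac14ff',\qquad\La=f(Q)=\frac{4y^2}{(1+y^2)^2},\qquad\omega=2-4Q.
\]
The function $G_0$ is periodic and of class $C^{1,1}$, and
\begin{equation}
DQ=\tfrac12\La,\qquad D\La=\omega\La,\qquad D^2Q=G_0(Q)=(1-2Q)\La.
\label{Q-id}
\end{equation}
As for $Q_j$, a subscript $j$ on $\La$ or $\omega$ means evaluation at $r/\la_j$.

\subsection{Linear estimates}

We use the Strichartz estimate \cite{KT} on $[t_0,t_1)\times\R^6$,
\begin{equation}
\|\Psi\|_{\cS}:=\|\Psi\|_{L^2L^4}+\|\nabla_{t,x}\Psi\|_{L^\infty L^2}\lesssim\|\nabla_{t,x}\Psi(t_0)\|_{L^2}+\|\Box\Psi\|_{L^1L^2},
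\label{Str}
\end{equation}
and the Landau-Kolmogorov inequality
\begin{equation}
\|h^{(i)}\|_{L^\infty(\R)}\lesssim\|h\|_{L^\infty(\R)}^{1-i/k}\|h^{(k)}\|_{L^\infty(\R)}^{i/k},\qquad0<i<k\le3.
\label{LK}
\end{equation}
We also need a Hardy-type inequality.

\begin{prop}
If $\nu\in\{0,1\}$ and $\|h\|+\|Dh\|<\infty$, then
\begin{equation}
\|h\|+\|Dh\|\lesssim\|(D+\nu-\omega)h\|+|\langle h,y^\nu\La\rangle|.
\label{coer}
\end{equation}
\end{prop}
\begin{proof}
With $b=\nu-\omega$, we have $\|(D+b)h\|^2=\|Dh\|^2+\langle(b^2-Db)h,h\rangle$, and $b^2-Db$ has positive limits at $0$ and $\infty$. Thus \eqref{coer} holds with its last term replaced by the $L^2$ norm of $h$ on a compact interval. If \eqref{coer} failed, Rellich's theorem would yield a nonzero element of the kernel of $D+b$ orthogonal to $y^\nu\La$. This is impossible, because the kernel is spanned by $y^{-\nu}\La$.
\end{proof}

\subsection{Asymptotics for the nonlinearity}

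From $\Th'=\int_0^\pi ra^{-1}dy$ and $\Th''=\int_0^\pi a^{-3}\sin^2y\,dy$, we see that $\Th(0)=2$, $N(r,\Th)=\Delta\Th$, and
\begin{equation}
\Th\sim1+r,\qquad0\le r\Th''\le\Th'\lesssim\min\{1,r\ell\},\qquad\lim_{r\to0}\frac{\Th'}{r\ell}=2.
\label{Theta}
\end{equation}
From now on, $S$ is viewed as a function of $r$ and $\phi=W/\Th$. It is $1$-periodic in $\phi$. If $\bar S(r)$ is its mean, then \eqref{NW} gives
\begin{equation}
N(r,\Th\phi)=\phi\,\Delta\Th+\frac\Th{r^2}G(r,\phi),\qquad G(r,\phi)=\int_0^\phi(\bar S-S)\,d\phi'.
\label{NG}
\end{equation}

\begin{prop}
With $D$ acting at fixed $\phi$, we have
\begin{gather}
|S_\phi|\lesssim1,\qquad|DS|\lesssim\min\{\kappa,f^{1/2}\},\qquad|S-6f|\lesssim\min\{\kappa,f\},\label{S-bd}\\
|G-G_0|+|DG|\lesssim\kappa f,\qquad|G_\phi-G_0'|\lesssim\kappa.\label{G-bd}
\end{gather}
As $r\to0$, $S_\phi\to6f'$ locally uniformly on $\R\setminus\Z$, and
\begin{equation}
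\frac{G-G_0}{r^2\ell}\to G_0\quad\text{uniformly in }\phi.
\label{G-lim}
\end{equation}
\label{prop-S}
\end{prop}
\begin{proof}
We may take $\phi\in[0,1]$, i.e., $u\in[0,\pi]$. Write $S=6\xi-b(r,\xi)$, with $\xi=\sin^2u$ and $b=r^2\xi^2/(r^2+\xi)^2$. Then $|rb_r|\le2b\le2\min\{r^2,\xi\}$ and $0\le b_\xi\le2r^4/a^4$. Differentiating $\int_0^ua\,dy=\Th\phi$, we get
\[
\xi_\phi=\frac{\Th\sin2u}a,\qquad\xi_r=\frac{\sin2u}a\Big(\Th'\phi-\int_0^u\frac ra\,dy\Big).
\]
Hence $|\xi_\phi|\lesssim1$, which gives $\xi\lesssim f$, and $|r\xi_r|\le2\Th'\min\{r,\xi^{1/2}\}$. As $r\to0$, we have $\cos u\to1-2\phi$ and so $\xi\to f$. These facts imply \eqref{S-bd} and the limit of $S_\phi$. Then \eqref{G-bd} follows, since $G$ and $G_0$ vanish on $\Z$.

For fixed $\phi\in(0,1)$, we have $\ell^{-1}\int_0^ua^{-1}dy\to1$, and so $S_r/(r\ell)\to-12(1-2\phi)^2$. Consequently,
\[
\frac{S-6f}{r^2\ell}\to-6(1-2\phi)^2=6f-6
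\]
boundedly. The limit has mean $-2$, so $(G_\phi-G_0')/(r^2\ell)\to4-6f$ in $L^1(0,1)$. This proves \eqref{G-lim}.
\end{proof}

\section{Consequences of energy conservation}\label{s-en}

Here we derive pointwise bounds for $u$, show that pairs of almost minimal energy are close to towers, and prove that a singularity requires a definite amount of energy.

\subsection{Basic bounds}

Solutions satisfy $e_t=\p_r(ra^2u_tu_r)$ and $|ra^2u_tu_r|\le e$, so energy travels at speed at most one. With $B(u)=\int_0^u|\sin y|^3dy$, we have the Bogomolny identity
\begin{equation}
e=\frac r2\left\{a^2u_t^2+r^2u_r^2+3\sin^2u+\Big(|\sin u|u_r\mp\frac{\sin^2u}r\Big)^2\right\}\pm\p_rB(u).
\label{Bog}
\end{equation}
Therefore
\begin{equation}
|B(u(t,r_2))-B(u(t,r_1))|\le E(t;r_1,r_2),\qquad B(m\pi)=mE_*.
\label{Bog2}
\end{equation}
Together with the Cauchy-Schwarz bound
\begin{equation}
|u(t,r_2)-u(t,r_1)|\le\frac1{r_1}\Big(\int_{r_1}^{r_2}u_r^2\,r^3dr\Big)^{1/2},
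\label{Strauss}
\end{equation}
this yields
\begin{equation}
|u-n\pi|\lesssim\frac1{1+r},\qquad|W-n\Th|\lesssim1.
\label{decay}
\end{equation}
The function $\varphi=\frac12\int_0^u|\sin y|\,dy$ satisfies $\sin^2u=f(\varphi)$ and $|W-2\varphi|\le r|u|$. By \eqref{dW} and the triangle inequality in $L^2(r\,dr)$, whenever $|u|\lesssim1$ on $(r_1,r_2)$ we have
\begin{equation}
E(t;r_1,r_2)^{1/2}=\left(\frac12\int_{r_1}^{r_2}\Big\{W_t^2+W_r^2+\frac{f(W/2)^2}{r^2}\Big\}r\,dr\right)^{1/2}+O(r_2).
\label{E-comp}
\end{equation}

\subsection{Pairs of almost minimal energy}

\begin{prop}
Consider a sequence of admissible pairs of degree $n\ge1$ with bounded energies. If their energies in $(0,R)$ satisfy $\limsup_kE_k(0,R)\le nE_*$ for every $R$, then they are $\delta_k$-close to towers, with $\delta_k\to0$.
\label{prop-var}
\end{prop}
\begin{proof}
Choose $R_k\to\infty$ such that $\limsup E_k(0,R_k)\le nE_*$. We omit the index $k$ from functions and scales. By \eqref{decay}, $u(R_k)\to n\pi$, so \eqref{Bog} gives
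\begin{equation}
\int_0^{R_k}(p^2+r^2u_r^2)\,r\,dr+\int_0^{R_k}(2D\varphi-f(\varphi))^2\,\frac{dr}r\to0.
\label{defect}
\end{equation}
By \eqref{Strauss} and \eqref{decay}, $u\to n\pi$ uniformly on $[\rho,\infty)$ for each $\rho>0$. Hence the first radius $\la_j$ at which $\varphi=j-\frac12$ tends to zero. Gronwall's inequality and \eqref{defect} show that
\[
\varphi(\la_j\,\cdot)\to j-1+Q\quad\text{in }H^1_{loc}(0,\infty),
\]
which forces $\la_j/\la_{j+1}\to0$.

If we let $k\to\infty$ and then $M\to\infty$, each interval $[\la_j/M,M\la_j]$ carries energy at least $E_*$, so the rest of $(0,R_k)$ carries none. In view of \eqref{Bog2}, we conclude that
\[
\sup|\varphi-q|\to0,\qquad\int_0^1(\varphi_r-q_r)^2\,r\,dr\to0.
\]
Since $|W/\Th-\varphi|\lesssim r$ and $|W/\Th-n|\lesssim|u-n\pi|$, it follows that $\sup|g|/\Th\to0$. Finally,
\[
g_r=2(\varphi_r-q_r)+(a-|\sin u|)u_r-(\Th-2)q_r+\Big(\int_0^u\frac ra\,dy-\Th'q\Big).
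\]
The second term is at most $r|u_r|$ in size. The last two are bounded and tend to zero pointwise. Thus $g_r\to0$ in $L^2((0,1),r\,dr)$.
\end{proof}

\subsection{Regularity in the absence of concentration}

As in \cite{GG}, we gain regularity by differentiating \eqref{eq-Phi} in time only.

\begin{prop}
There is $\epsilon_0>0$ such that, if $T<\infty$, then $E(t;0,T-t)\ge\epsilon_0$ for all $t\in[0,T)$.
\label{prop-small}
\end{prop}
\begin{proof}
Since $|W|\ge\frac12\sin^2u$, we have $|F_\Phi|\lesssim|\Phi|$ and $|F|\lesssim\Phi^2$. The relations $\p_\Phi=(1+\sigma^2)^{-1/2}\p_v$, $\p_v\sigma=\cos u$, $\p_v\cos u=-r^2\sigma$, and $r|\sigma|\le1$ show that $F_{\Phi\Phi}$ and $F_{\Phi\Phi\Phi}$ are bounded.

If the claim fails, then $E(t_0;0,R)<\epsilon_0$ for some $t_0$ and some $R>T-t_0$. By \eqref{Bog2}, $|u(t_0)|\le\pi/2$ on $[0,R]$, and there $r(W_t^2+W_r^2+W^2/r^2)\lesssim e$. So we can extend $(\Phi,\Phi_t)(t_0)$ from the ball of radius $R$ to smooth, compactly supported data of size $O(\epsilon_0^{1/2})$ in $\dot H^1\times L^2(\R^6)$. Let $\Phi$ now denote the solution to \eqref{eq-Phi} with these data. By finite speed of propagation, \eqref{decay}, and \eqref{cont}, we reach a contradiction once we show that $\Phi$ is bounded on every bounded interval $[t_0,t_1)$ on which it is smooth.

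A continuity argument based on \eqref{Str} gives $\|\Phi\|_{\cS}+\|\Phi\|_{L^\infty L^3}\lesssim\epsilon_0^{1/2}$. For $k=1,2,3$, we have $|\Box\p_t^k\Phi|\lesssim|\Phi||\p_t^k\Phi|+b_k$, where
\[
b_1=0,\qquad b_2=\Phi_t^2,\qquad b_3=|\Phi_t\Phi_{tt}|+|\Phi_t|^3.
\]
We apply \eqref{Str} and the embedding $\dot H^2(\R^6)\subset L^6$, and we absorb the term containing $|\Phi|$ each time. This gives
\begin{align*}
\|\p_t^k\Phi\|_{\cS}&\lesssim\|\nabla_{t,x}\p_t^k\Phi(t_0)\|_{L^2}+\|b_k\|_{L^1L^2},\\
\|\p_t^k\Phi\|_{L^\infty L^6}&\lesssim\|\p_t^{k+1}\Phi\|_{\cS}+\|b_k\|_{L^\infty L^2}.
\end{align*}
Hence the following norms are finite, in this order:
\[
\|\Phi_t\|_{\cS},\quad\|\Phi_{tt}\|_{\cS},\quad\|\Phi_t\|_{L^\infty L^6},\quad\|\Phi_{ttt}\|_{\cS},\quad\|\Phi_{tt}\|_{L^\infty L^6}.
\]
In particular $\Phi\in L^\infty L^6$. Now $\Phi$ is supported in a fixed ball and $|\Delta_x\Phi|\lesssim|\Phi_{tt}|+\Phi^2$. Elliptic regularity puts $\Phi$ in $L^\infty W^{2,3}\subset L^\infty L^8$, and then in $L^\infty W^{2,4}\subset L^\infty_{t,x}$.
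\end{proof}

\section{Analysis away from the origin}\label{s-away}

We show that energy which does not radiate must gather at $r=0$. For $m\in\Z$, \eqref{eq-W} and \eqref{NW} imply that $\psi=r^{1/2}(W-m\Th)$ solves
\begin{equation}
\psi_{tt}-\psi_{rr}=\cG(r,\psi):=-\frac1{r^2}\int_0^\psi\Big\{\frac{15}4-S\Big(r,\frac\xi{r^{1/2}\Th}\Big)\Big\}d\xi.
\label{eq-psi}
\end{equation}
Since $0\le S\le6$, and $S_\phi$ and $S_{\phi\phi}$ are bounded for $r\ge1$, we have
\begin{equation}
|\cG_\psi|\le\frac{15}{4r^2}\quad(r>0),\qquad|\cG_{\psi\psi}|\lesssim r^{-7/2},\quad|\cG_{\psi\psi\psi}|\lesssim r^{-5}\quad(r\ge1).
\label{cG-bd}
\end{equation}
We write $\cG[\psi](t,r)=\cG(r,\psi(t,r))$.

\subsection{Global solutions}

\begin{prop}
If $T=\infty$, then $E(t;\rho,R)\to0$ as $t\to\infty$, for all $0<\rho<R<\infty$.
\label{prop-led}
\end{prop}
\begin{proof}
We take $m=n$. By \eqref{decay}, $|\psi|\lesssim r^{1/2}$ and $|\cG[\psi]|\lesssim r^{-3/2}$. If $t+r$ is large, integration along characteristics gives
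\begin{equation}
\aligned
(\psi_t+\psi_r)(t,r)&=\int_0^t\cG[\psi](t-s,r+s)\,ds,\\
(\psi_t-\psi_r)(t,r)&=\Psi(t-r)-\int_0^\infty\cG[\psi](t+s,r+s)\,ds,
\endaligned
\label{char}
\end{equation}
where $\Psi(\tau)=\lim_{t\to\infty}(\psi_t-\psi_r)(t,t-\tau)$. As $\psi_t-\psi_r=r^{1/2}a(u_t-u_r)+O(r^{-1/2})$, Fatou's lemma shows that $\Psi\in L^2(\R)$.

Let $t_k\to\infty$. By the energy bound and the Arzel\`a-Ascoli theorem, a subsequence of $\psi(t_k+\cdot,\cdot)$ converges locally uniformly on $\R\times(0,\infty)$ to a weak solution $\psi_*$ of \eqref{eq-psi}. The integrals in \eqref{char} then converge locally uniformly, and $\Psi(t_k+\cdot)\to0$ in $L^2_{loc}$. Hence $\psi_*$ is $C^1$, the first derivatives converge in $L^2_{loc}(0,\infty)$ at each time, and
\begin{equation}
\p_t\psi_*(t,r)=\frac12\int_0^\infty\big\{\cG[\psi_*](t-s,r+s)-\cG[\psi_*](t+s,r+s)\big\}ds.
\label{nonrad}
\end{equation}
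It suffices to prove that $\psi_*=0$.

We first show that $\psi_*$ is static. Set $\mu_i(r)=\sup_t|\p_t^i\psi_*(t,r)|$, so that $\mu_0\lesssim r^{1/2}$ and $\mu_1\lesssim r^{-1/2}$. Let $1\le i\le3$ and $r\ge1$, and suppose that $\p_t^i\psi_*$ is continuous with $\mu_i$ finite. The chain rule, \eqref{cG-bd}, and \eqref{LK} give
\begin{equation}
|\p_t^i\cG[\psi_*]|\le\Big(\frac{15}4+\frac Cr\Big)\frac{\mu_i(r)}{r^2}.
\label{tame}
\end{equation}
Differentiating \eqref{nonrad}, we find inductively that $\p_t^i\psi_*$ is continuous and $\mu_i\lesssim r^{1/2-i}$ for $i\le3$ and $r\ge1$. Now we differentiate \eqref{nonrad} twice and apply the mean value theorem to the integrand. By \eqref{tame},
\[
\mu_3(r)\le\Big(\frac{15}4+\frac Cr\Big)\int_r^\infty(r'-r)\frac{\mu_3(r')}{r'^2}\,dr'.
\]
Since $\int_r^\infty(r'-r)r'^{-9/2}dr'=\frac4{35}r^{-5/2}$, the finite number $\sup_{r\ge R_1}r^{5/2}\mu_3(r)$ is at most $\frac37+\frac C{R_1}$ times itself. Thus $\mu_3=0$ on $[R_1,\infty)$ for some large $R_1$, and $\mu_1=0$ there by \eqref{LK}. The mean value theorem applied to \eqref{nonrad} itself now gives
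\[
\mu_1(r)\le\frac{15}4\int_r^{R_1}\frac{\mu_1(r')}{r'}\,dr',\qquad0<r<R_1,
\]
so $\mu_1\equiv0$ by Gronwall's inequality.

Thus $\psi_*$ comes from a static solution $u_*$ of \eqref{main} on $(0,\infty)$, which has finite energy and obeys \eqref{decay}. The quantity
\[
\mathcal K=a^2(Du_*)^2-3r^2\sin^2u_*-\sin^4u_*
\]
is integrable against $dr/r$, and \eqref{main} gives $D\mathcal K=-2r^2\{(Du_*)^2+3\sin^2u_*\}$. A monotone function integrable against $dr/r$ is zero. Hence $u_*$ is constant, and $u_*=n\pi$.
\end{proof}

\subsection{Solutions that blow up}

The next result is the counterpart of a well-known fact for equivariant wave maps \cite{ST}.

\begin{prop}
If $T<\infty$, then $E(t;\rho(T-t),T-t)\to0$ as $t\to T$, for every $\rho\in(0,1)$.
\label{prop-ss}
\end{prop}
\begin{proof}
The energy flux through the cone $r=T-t$ is finite:
\begin{equation}
\int_0^T\Big\{a^2(u_t-u_r)^2+\frac{\sin^4u}{r^2}\Big\}\,r\,\Big|_{r=T-t}\,dt\le2E.
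\label{flux}
\end{equation}
It follows that $B(u(t,T-t))$ has bounded variation and that $u(t,T-t)\to m\pi$ for an integer $m$, which we use to define $\psi$. Given $\tau_k\to0$, put
\[
\psi_k(t,r)=\tau_k^{-1/2}\psi(T+\tau_kt,\tau_kr),\qquad0<r\le-t\le T/\tau_k.
\]
Then $|\psi_k|\lesssim r^{1/2}$ and $|(\p_{tt}-\p_{rr})\psi_k|\lesssim r^{-2}|\psi_k|$. A subsequence converges locally uniformly on $\{0<r\le-t\}$ to a function $\psi_*$ that vanishes on $r=-t$. Integrating along incoming rays back to the smooth initial data, we get, locally uniformly,
\begin{equation}
|(\p_t+\p_r)\psi_k(t,r)|\lesssim\int_0^\infty\frac{|\psi_*(t-s,r+s)|}{(r+s)^2}\,ds+o(1).
\label{incoming}
\end{equation}

Fix $r_0>0$, and let $\mu(\xi)$ be the supremum of $r^{-1/2}|\psi_*|$ over $\{t+r=-\xi,\ r\ge r_0\}$. On this set, the integral in \eqref{incoming} is at most $2r_0^{-1/2}\mu(\xi)$. Integration along outgoing rays up to $r=-t$ gives $\mu(\xi)\lesssim r_0^{-1}\int_0^\xi\mu$. Hence $\psi_*=0$, and $(\p_t+\p_r)\psi_k\to0$ locally uniformly.

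Next, $(\p_t-\p_r)\psi_k(-1,r)$ differs by $o(1)$, uniformly for $r\in[\rho,1]$, from the value of $(\p_t-\p_r)\psi_k$ at the point $(-\frac{1+r}2,\frac{1+r}2)$. On the cone $r=T-t$, we have $\psi_t-\psi_r=r^{1/2}a(u_t-u_r)+o(r^{-1/2})$. By \eqref{flux}, these values tend to zero in $L^2(\rho,1)$. So $\psi_k$ and its first derivatives at $t=-1$ tend to zero in $L^2(\rho,1)$, and the claim follows from \eqref{E-comp}.
\end{proof}

\section{Analysis near the origin}\label{s-near}

In this section, we show that the energy gathering at $r=0$ is carried by instantons, and we deduce Theorem \ref{th-quant}. The use of the second multiplier below comes from \cite{JK}.

\begin{prop}
Let $\tau_k\to0$ and $I_k=[t_k,t_k+\tau_k]\subset[0,T)$. Assume that $\sup_{t\in I_k}E(t;\rho\tau_k,\tau_k)\to0$ for every $\rho\in(0,1)$. Then, along a subsequence, there are $s_k\in I_k$ and integers $m_\pm\ge0$ such that
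\[
E(s_k;0,\tau_k)\to(m_++m_-)E_*,\qquad u(s_k,\tau_k)\to(m_+-m_-)\pi.
\]
\label{prop-bub}
\end{prop}
\begin{proof}
Let $w=w_k(t,r)=\frac12W(t_k+\tau_kt,\tau_kr)$ on $[0,1]^2$. By \eqref{Theta}, \eqref{NG}, and \eqref{G-bd},
\begin{equation}
w_{tt}-\Delta w+r^{-2}G_0(w)=O(\tau_k^2\ell(\tau_kr)).
\label{eq-w}
\end{equation}
By \eqref{E-comp}, energies may be computed, up to $o(1)$, with the density $r(2w_t^2+2w_r^2+f(w)^2/(2r^2))$. Define the uniformly bounded functions
\[
\mathcal T_k(t)=\int_0^1w_t^2\,r\,dr,\qquad J_k(t)=\int_0^1\big\{2\pi\cos(2\pi w)(Dw)^2+\sin(2\pi w)G_0(w)\big\}\frac{dr}r.
\]
Let $\chi$ be a smooth cutoff, equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. From \eqref{eq-w} and the hypothesis we obtain, uniformly in $t$,
\begin{align*}
\frac d{dt}\int\chi w_tw_r\,r^2dr&=-\mathcal T_k+o(1),\\
\frac d{dt}\int\chi w_t\sin(2\pi w)\,r\,dr&=-J_k+O(\mathcal T_k)+o(1).
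\end{align*}
Both integrals on the left tend to zero uniformly, because the energy concentrates at $r=0$. Hence $\int_0^1\mathcal T_k\to0$ and $\int_{1/3}^{2/3}J_k\to0$. By the weak $L^1$ bound, the maximal function of $\mathcal T_k$ is $o(1)$ outside a set of measure $o(1)$. We can therefore pick $\theta_k\in[\frac13,\frac23]$ with
\begin{equation}
\sup_{0<\nu<1/3}\frac1\nu\int_{\theta_k-\nu}^{\theta_k+\nu}\mathcal T_k\,dt\to0,\qquad\limsup_kJ_k(\theta_k)\le0.
\label{good}
\end{equation}
In particular, $\mathcal T_k(\theta_k)\to0$. We set $s_k=t_k+\tau_k\theta_k$.

Suppose that $f(w(\theta_k,\nu_k))\ge\frac14$ for some $\nu_k\in(0,1]$. The hypothesis forces $\nu_k\to0$. By \eqref{good}, a subsequence of $\tilde w_k=w(\theta_k+\nu_kt,\nu_kr)$ converges locally uniformly to a finite energy solution $w_*(r)$ of $D^2w_*=G_0(w_*)$ with $w_*(1)\notin\Z$. The first integral $4(Dw_*)^2=f(w_*)^2$ shows that $w_*=m\pm Q(\cdot/\la)$ for some $m\in\Z$ and $\la>0$.

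This convergence is strong in $H^1_{loc}(0,\infty)$ at $t=0$. Indeed, $\xi_k=r^{1/2}(\tilde w_k-w_*)$ and $(\p_{tt}-\p_{rr})\xi_k$ tend to zero locally uniformly, and $\p_t\xi_k\to0$ in $L^2_{loc}$ of spacetime. Testing against $\xi_k$ times a cutoff gives the same for $\p_r\xi_k$. The local energy inequality for the one-dimensional wave equation transfers this to $t=0$.

Each such sequence $\nu_k$ thus accounts for energy $E_*$. After passing to a subsequence, there is a maximal finite family $\nu_k^1\ll\dots\ll\nu_k^{m_++m_-}$ of them, where $m_\pm$ counts the limits with the sign $\pm$. For large $M$ and $k$, maximality gives $f(w(\theta_k))<\frac14$ on
\[
\Omega=(0,1]\setminus\bigcup_i[\nu_k^i/M,M\nu_k^i].
\]
There, the integrand of $J_k$ is comparable to $(Dw)^2+f(w)^2$. For each limit $w_*$, the integrand equals $D(\sin(2\pi w_*)Dw_*)$ and has integral zero. By \eqref{good}, the energy in $\Omega$ tends to zero as $k\to\infty$ and then $M\to\infty$. This proves the first claim. The second one holds because $w(\theta_k,0)=0$, $f(w(\theta_k,1))\to0$, and $w(\theta_k)$ stays within $\frac18$ of a single integer on each component of $\Omega$.
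\end{proof}

\begin{proof}[Proof of Theorem \ref{th-quant}]
For (a), Proposition \ref{prop-led} lets us choose $\tau_k\to0$ so slowly that $\sup_{t\ge t_k}E(t;\tau_k^2,1/\tau_k)\to0$. We apply Proposition \ref{prop-bub}. By \eqref{Bog2} and \eqref{decay}, $m_+-m_-=n$. Since $E(t_k;0,R)$ lies between $E(s_k;0,R-\tau_k)$ and $E(s_k;0,R+\tau_k)$, it has the stated limit.

For (b), Proposition \ref{prop-ss} allows us to apply Proposition \ref{prop-bub} with $t_k=T-2\tau_k$. It also shows that $E(s_k;\tau_k,T-s_k)\to0$, which gives both limits. Finally, $m_++m_-\neq0$ by Proposition \ref{prop-small}.
\end{proof}

\section{Weighted analysis near a tower}\label{s-weight}

We now assume the hypotheses of Theorem \ref{th-collapse}. Until the end of its proof, $o(1)$ denotes a quantity that tends to zero with $\delta_0$, uniformly in $t\in[t_0,T)$, in $r$, and in the solution. The goal of this section is an integrated decay estimate for $g$.

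\subsection{Modulation}

We fix the scales by requiring
\begin{equation}
\langle g,\La_j\rangle=0,\qquad1\le j\le n.
\label{orth}
\end{equation}
The derivative of the left-hand side with respect to $\log\la_k$ is
\[
\mathcal J_{jk}=\tfrac12\langle\Th\La_k,\La_j\rangle-\delta_{jk}\langle g,D\La_j\rangle.
\]
At scales satisfying \eqref{close} with $\delta_0$, we have $\langle g,\La_j\rangle=o(1)$, and $\mathcal J$ is close to $\frac43\,\mathrm{Id}$ on a neighborhood of fixed size in the variables $\log\la_k$. So this neighborhood contains exactly one solution of \eqref{orth}, at distance $o(1)$ from its center. Any two choices of scales satisfying \eqref{close} differ by factors $1+o(1)$. Hence this solution does not depend on the choice, and it is smooth in $t$. It satisfies \eqref{close} with a constant $\delta=o(1)$.

With the convention $\la_{n+1}=\infty$, we set
\[
\beta_j=\frac{\dot\la_j}{\la_j},\qquad Z=\frac\Th2\sum_k\beta_k\La_k,\qquad\Gamma=\ell(\la_1)+\la_2^{-2}.
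\]
Differentiating \eqref{orth} gives
\[
\sum_k\frac{\la_j}{\la_k}\mathcal J_{jk}\dot\la_k=-\la_j\langle p,\La_j\rangle.
\]
The right-hand side is $o(1)$, by \eqref{close} on $r\le1$ and the energy bound on $r\ge1$. For $j\ne k$, we have $\mathcal J_{jk}\lesssim\rho^2|\log\rho|$, where $\rho\le\delta$ is the ratio of the two scales. So the matrix on the left is $\frac43\,\mathrm{Id}+o(1)$. Using also $|g_r|\lesssim a|u_r|+1$ and $\La_j\lesssim\la_j^2r^{-2}$ for $r\ge1$, we obtain
\begin{equation}
|\dot\la_j|+\|\La_jg\|+\|\La_jDg\|+\|r\La_jp\|=o(1).
\label{small}
\end{equation}

For each $j$, \eqref{eq-W} can be written as
\begin{equation}
g_t=p+Z,\qquad p_t=-H_jg+\cN_j-\cR.
\label{sys}
\end{equation}
Here, by \eqref{NW},
\[
H_j=-\Delta+\frac{4-6\La_j}{r^2},\qquad\cN_j=\frac{\hat S-6\La_j}{r^2}\,g,\qquad\hat S=\int_0^1S\Big(r,q+\frac{\tau g}\Th\Big)d\tau,
\]
and, by \eqref{Q-id} and \eqref{NG}, $\cR=N(r,\Th q)-\Delta(\Th q)=\cR_1+\cR_2$, with
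\[
\cR_1=\frac\Th{r^2}\Big\{G_0(q)-\sum_kG_0(Q_k)\Big\},\qquad\cR_2=\frac\Th{r^2}\big\{G(r,q)-G_0(q)\big\}-\frac{\Th'}r\sum_k\La_k.
\]

\subsection{The force acting on the tower}

\begin{prop}
We have
\begin{gather}
\|r\cR\|^2+\|rD\cR\|^2=o(1)\Gamma,\label{R-size}\\
-\sum_j\langle\cR,Q_j^2\rangle=2\ell(\la_1)+8\la_2^{-2}+o(1)\Gamma.\label{force}
\end{gather}
\end{prop}
\begin{proof}
Since $G_0$ is periodic and $C^{1,1}$, with $G_0(0)=0$,
\[
|G_0(\phi+\phi')-G_0(\phi)-G_0(\phi')|\lesssim f(\phi)f(\phi'),\qquad|G_0'(\phi+\phi')-G_0'(\phi)|\lesssim f(\phi').
\]
Hence $|\cR_1|+|D\cR_1|\lesssim\Th r^{-2}\sum_{k<l}\La_k\La_l$, where $\Th r^{-2}\La_l\lesssim\la_l^{-2}$. Treating $\cR_2$ with \eqref{Theta} and \eqref{G-bd}, we get
\begin{equation}
|\cR|+|D\cR|\lesssim\sum_k\big(\ell(r)+\la_{k+1}^{-2}\big)\La_k.
\label{R-pt}
\end{equation}
As $\ell(\la y)\le\ell(\la)+|\log y|$, the left-hand side of \eqref{R-size} is at most a multiple of $\sum_k\la_k^2(\ell(\la_k)^2+\la_{k+1}^{-4})=o(1)\Gamma$.

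For \eqref{force}, the terms of \eqref{R-pt} with $k\ge2$ have integral $O(\ell(\la_k)+\la_{k+1}^{-2})=o(1)\la_2^{-2}$ against $dr/r$. The term with $k=1$ is at most $\Gamma(1+|\log y|)\La(y)$, where $y=r/\la_1$. It is therefore enough to compute the contribution of $y$ in a fixed compact subset of $(0,\infty)$. There, $Q_j=o(1)$ for $j\ge2$, and $q-Q_1=(1+o(1))r^2\la_2^{-2}$. Since $G_0'(Q_1)-G_0'(0)=-6\La_1$, we find
\[
\cR_1=(-12\La_1+o(1))\la_2^{-2}.
\]
By \eqref{G-lim}, \eqref{Theta}, and \eqref{Q-id},
\[
\cR_2=(2G_0(Q_1)-2\La_1+o(1))\ell(\la_1)=(-4Q_1\La_1+o(1))\ell(\la_1).
\]
Finally, $\La\,dy/y=2\,dQ$ gives $\langle\La,Q^2\rangle=\frac23$ and $\langle\La,Q^3\rangle=\frac12$.
\end{proof}

\subsection{Localization}

Take a smooth nondecreasing $\vartheta$, equal to $0$ on $(-\infty,-\frac12]$ and to $1$ on $[-\frac14,\infty)$. Put $\vartheta_1=1$, $\vartheta_{n+1}=0$, and
\[
\vartheta_j=\vartheta\Big(\frac{\log(r/\la_j)}{|\log\delta|}\Big)\quad(2\le j\le n),\qquad\chi_j=\vartheta_j-\vartheta_{j+1}.
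\]
Then $\sum\chi_j=1$, $\chi_j=1$ on $[\delta^{1/4}\la_j,\delta^{-1/2}\la_j]$, and, by \eqref{small},
\begin{equation}
r|\p_r\chi_j|+r|\p_t\chi_j|=o(1).
\label{chi}
\end{equation}
Let $\Omega_j$ be the support of $\chi_j$, and let $\|\cdot\|_j$ be the norm $\|\cdot\|$ restricted to $\Omega_j$. For $k\ne j$, $\Th\La_k$ is $o(1)$ on $\Omega_j$, both pointwise and in $\|\cdot\|_j$. Since $(D-\omega_j)(\Th\La_j)=r\Th'\La_j$ and $\|r\La_j\|\lesssim\la_j$, this implies
\begin{equation}
\|(D-\omega_j)Z\|_j+\|D(D-\omega_j)Z\|_j=o(1)|\beta|.
\label{AZ}
\end{equation}

We also claim that
\begin{equation}
|\cN_j|+|D\cN_j|\le o(1)\,\frac{|g|+|Dg|}{r^2}\quad\text{on }\Omega_j.
\label{N-bd}
\end{equation}
On $\Omega_j$, the argument $\phi=q+\tau g/\Th$ of $S$ satisfies
\[
\phi=j-1+Q_j+o(1),\qquad D\phi=\tfrac12\La_j+o(1)+O(|Dg|/\Th).
\]
Consider $S-6\La_j$, $DS$, and $(S_\phi-6f'(Q_j))\La_j$, with $S$ and its derivatives evaluated at $(r,\phi)$, and fix $\epsilon>0$. Where $\La_j\le\epsilon$, all three are $O(\epsilon^{1/2})+o(1)$ by \eqref{S-bd}. Where $\La_j\ge\epsilon$, we have $r=o(1)$ and $\phi$ stays away from $\Z$, so they are $o(1)$ by Proposition \ref{prop-S}. As $\epsilon$ is arbitrary,
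\[
\hat S-6\La_j=o(1),\qquad D(\hat S-6\La_j)=o(1)+O(|Dg|/\Th).
\]
Since $|g|/\Th\le\delta$, this proves \eqref{N-bd}.

\subsection{The $r$-weighted estimate}

Let $A_j=\p_r-\omega_j/r$ and $A_j^*=-\p_r-(1+\omega_j)/r$. From \eqref{Q-id},
\[
A_j^*A_j=H_j,\qquad r^{1/2}A_jA_j^*r^{-1/2}=-\p_{rr}+\frac{P_j}{r^2},\qquad P_j=\frac34+8(1-Q_j)^2.
\]
What matters is that $P_j$ is positive and decreasing in $r$. We introduce
\[
z_j=r^{1/2}A_jg,\qquad\eta_j=r^{1/2}A_jp+\p_rz_j,\qquad h=g_t+g_r,
\]
\[
\cM=\sum_j\int_0^\infty\chi_j^2\Big(r\eta_j^2+\frac{P_jz_j^2}r\Big)dr,\qquad\cD=\|g/r\|^2+\|g_r\|^2+\|h\|^2+\|Dh\|^2.
\]
These quantities are finite, and no boundary terms arise below. Indeed, $g$, $p$, and their $D$-derivatives are $O(r^2)$ at the origin, while $p=0$ and $g=\Th(n-q)=O(1/r)$ for large $r$. We do not assume that $\cM$ is small.

\begin{prop}
There is $c>0$, independent of $\delta_0$, such that
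\begin{equation}
\dot\cM\le-c\,\cD+o(1)(|\beta|^2+\Gamma).
\label{M-dot}
\end{equation}
\end{prop}
\begin{proof}
The first step is to compare $\cD$ with
\[
\cB=\sum_j\int_0^\infty\chi_j^2\Big(\eta_j^2+\frac{P_jz_j^2}{r^2}\Big)dr.
\]
From the definitions,
\[
r^{-1/2}z_j=(D+1-\omega_j)\frac gr,\qquad r^{1/2}\eta_j=(D-\omega_j)(h-Z)+O\Big(|g_r|+\frac{|g|}r\Big).
\]
With \eqref{AZ}, this gives
\begin{equation}
\int_{\Omega_j}\Big(\eta_j^2+\frac{z_j^2}{r^2}\Big)dr\lesssim\cD+|\beta|^2.
\label{B-up}
\end{equation}
Conversely, we apply \eqref{coer}, rescaled to $\la_j$, to $\chi_jg/r$ with $\nu=1$. The scalar product is $o(1)\|g/r\|$ by \eqref{orth}, and so is the commutator with $\chi_j$ by \eqref{chi}. Summing in $j$ yields $\|g/r\|^2+\|g_r\|^2\lesssim\cB$. Next, \eqref{orth} implies
\[
\langle h,\La_j\rangle=\beta_j\langle g,D\La_j\rangle+\langle g_r,\La_j\rangle=o(1)|\beta|+O(\cB^{1/2}).
\]
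The same argument applied to $\chi_jh$ with $\nu=0$, together with \eqref{AZ}, now gives
\begin{equation}
\cD\lesssim\cB+o(1)|\beta|^2.
\label{B-low}
\end{equation}

The second step is to write the equations for $z_j$ and $\eta_j$. Since $\p_tA_j=-2\beta_j\La_j/r$, the system \eqref{sys} becomes
\[
(\p_t+\p_r)z_j=\eta_j+X_j,\qquad(\p_t-\p_r)\eta_j=-\frac{P_jz_j}{r^2}+\p_rX_j+\tilde X_j,
\]
where
\begin{align*}
X_j&=r^{-1/2}\big\{(D-\omega_j)Z-2\beta_j\La_jg\big\},\\
\tilde X_j&=r^{-1/2}\big\{(D-\omega_j)(\cN_j-\cR)-2\beta_j\La_jp\big\}.
\end{align*}
By \eqref{small}, \eqref{R-size}, \eqref{AZ}, and \eqref{N-bd},
\begin{equation}
\int_{\Omega_j}\big\{X_j^2+(DX_j)^2+r^2\tilde X_j^2\big\}dr\le o(1)(\cD+|\beta|^2+\Gamma).
\label{X-bd}
\end{equation}

In the last step, we differentiate $\cM$. Under the integral, we replace $\p_t$ by $\p_t-\p_r$ in the first term and by $\p_t+\p_r$ in the second. The products $P_jz_j\eta_j/r$ cancel, and we obtain
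\begin{align*}
\dot\cM=-\cB&+\sum_j\int\chi_j^2\frac{z_j^2}r(\p_t+\p_r)P_j\,dr\\
&+\sum_j\int\Big\{r\eta_j^2(\p_t-\p_r)\chi_j^2+\frac{P_jz_j^2}r(\p_t+\p_r)\chi_j^2\Big\}dr\\
&+2\sum_j\int\chi_j^2\Big\{\eta_j(DX_j+r\tilde X_j)+\frac{P_jz_j}rX_j\Big\}dr.
\end{align*}
The first sum is at most $o(1)\cB$, because $\p_rP_j\le0$ and $r|\p_tP_j|\lesssim|\dot\la_j|$. The second one is $o(1)(\cD+|\beta|^2)$ by \eqref{chi} and \eqref{B-up}. The third one is at most $\frac12\cB+o(1)(\cD+|\beta|^2+\Gamma)$ by \eqref{X-bd}. Now \eqref{M-dot} follows from \eqref{B-low}.
\end{proof}

\section{The Riccati inequality and the end of the argument}\label{s-final}

We measure the rate of collapse by
\[
Y=\sum_j\langle p,Q_j^2\rangle,
\]
which is roughly $-\frac23\sum_j\dot\la_j/\la_j$. We show that $Y$ increases up to an error controlled by \eqref{M-dot}.

\begin{prop}
If $\delta_0$ is small, then
\begin{equation}
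\dot Y\ge\tfrac12|\beta|^2+\Gamma-C\cD,
\label{Y-dot}
\end{equation}
with $C$ independent of $\delta_0$.
\end{prop}
\begin{proof}
The function $Q_j^2/r^2=\La_j/(4\la_j^2)$ lies in the kernel of $H_j$, which is symmetric for the measure $r\,dr$. Thus $\langle H_jg,Q_j^2\rangle=0$, and \eqref{sys} gives
\[
\dot Y=\sum_j\big\{-\beta_j\langle p,Q_j\La_j\rangle+\langle\cN_j,Q_j^2\rangle-\langle\cR,Q_j^2\rangle\big\}.
\]
Since $p=h-g_r-Z$ and $\langle\La,Q\La\rangle=\frac23$, the first terms add up to
\[
\big(\tfrac23+o(1)\big)|\beta|^2+O(|\beta|\cD^{1/2}).
\]
For the second ones, \eqref{S-bd} gives $|\hat S-6\La_j|\lesssim|g|+\kappa+\sum_{k\ne j}\La_k$ on all of $(0,\infty)$. Moreover, $\|\kappa/r\|\lesssim1$ and, for $k\neq j$,
\[
\|\La_kQ_j^2/r\|\lesssim\frac1{\max\{\la_j,\la_k\}}\le\frac1{\la_2}.
\]
Hence $|\langle\cN_j,Q_j^2\rangle|\lesssim\cD+(\Gamma\cD)^{1/2}$. By \eqref{force}, the last terms add up to at least $(2-o(1))\Gamma$. Young's inequality finishes the proof.
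\end{proof}

\begin{proof}[Proof of Theorem \ref{th-collapse}]
Choose $K$ large and then $\delta_0$ small. By \eqref{M-dot} and \eqref{Y-dot}, the function $\cF=Y-K\cM$ satisfies
\[
\dot\cF\ge\tfrac14(|\beta|^2+\Gamma+\cD).
\]
Let $L=\log(1/\la_1)\ge1$. We apply the Cauchy-Schwarz inequality on $r\le1$ and the energy bound on $r\ge1$. Since $\|p\|\lesssim\cD^{1/2}+|\beta|$ and $\Gamma\ge1$, we get
\[
\cF\le Y\lesssim L^{1/2}\|p\|+1\lesssim(L\dot\cF)^{1/2}.
\]
As $\dot L=-\beta_1$, we arrive at
\begin{equation}
\dot\cF\gtrsim1+\dot L^2+\frac{\max\{\cF,0\}^2}L.
\label{Ric}
\end{equation}

If $T=\infty$, then \eqref{Ric} shows that $\cF(t_1)\ge3$ at some time $t_1$. After any such time,
\[
\frac{\dot\cF}{\cF}\gtrsim\frac{|\dot L|}{L^{1/2}},\qquad\text{so}\qquad L\lesssim L(t_1)+\log^2\cF.
\]
We insert this into $\dot\cF\gtrsim\cF^2/L$ and integrate, to find
\begin{equation}
T-t_1\lesssim\int_{\cF(t_1)}^\infty\frac{L(t_1)+\log^2\xi}{\xi^2}\,d\xi\lesssim\frac{L(t_1)+\log^2\cF(t_1)}{\cF(t_1)}.
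\label{life}
\end{equation}
Hence $T$ is finite.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main-th}, parts \textup{(i)} and \textup{(ii)}]
By the symmetries $u\mapsto-u$ and $t\mapsto-t$, we may take $n\ge0$ and consider positive times.

Suppose that $T=\infty$. In Theorem \ref{th-quant}(a), we have $m_++m_-=n+2m_-$, so the energy bound forces $m_-=0$. As the sequence $t_k$ is arbitrary,
\begin{equation}
\lim_{t\to\infty}E(t;0,R)=nE_*\quad\text{for all }R>0.
\label{trap}
\end{equation}
If $n\ge1$, Proposition \ref{prop-var} shows that $u$ is $\delta_0$-close to a tower at all large times. This contradicts Theorem \ref{th-collapse} and proves (i).

If $n=0$ and $T<\infty$, we apply Theorem \ref{th-quant}(b), and we use \eqref{Bog2} on $r\ge T-s_k$. This gives
\[
E\ge(m_++m_-+|m_+-m_-|)E_*\ge2E_*,
\]
contrary to the hypothesis. So $T=\infty$, and \eqref{trap} completes (ii).
\end{proof}

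\section*{Appendix}

We construct the data promised in the introduction.

First, we modify $2\arctan r$ so that it equals $0$ near the origin and $\pi$ near infinity. This can be done with an arbitrarily small change in the quartic part of the energy. Shrinking the resulting function leaves the quartic part unchanged and makes the quadratic part arbitrarily small. We thus get a \textit{kink} of energy arbitrarily close to $E_*$, which varies only on a compact subset of $(0,\infty)$, as near the origin as we wish. Energies add when kinks vary on disjoint intervals. Together with \eqref{Bog2}, this shows that the infimum of $E$ in degree $n$ is $|n|E_*$. In particular, the hypothesis of Theorem \ref{main-th} is met in every degree.

\begin{proof}[Proof of Theorem \ref{main-th}, part \textup{(iii)}]
We begin with solutions of degree one that collapse quickly. Let $\chi$ be the cutoff from Section \ref{s-near}. For small $\mu>0$, write $Q_\mu=Q(r/\mu)$ and $\La_\mu=\La(r/\mu)$, and prescribe
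\begin{gather*}
W(0)=\Th Q_\mu+g_0,\qquad W_t(0)=\mu^{-1/2}\La_\mu\,\chi(r/\sqrt\mu),\\
g_0=-(\Th-2)Q_\mu\,\chi(r/\mu)+\Th(1-Q_\mu)\big(1-\chi(r/\sqrt\mu)\big).
\end{gather*}
Near the origin $W(0)=2Q_\mu$, so $\Phi(0)$ and $\Phi_t(0)$ are smooth on $\R^6$. For $r\ge\sqrt\mu$, the data equal $(\Th,0)$. They are therefore admissible of degree one, and their energy tends to $E_*$ as $\mu\to0$, by \eqref{E-comp}. By energy conservation and Proposition \ref{prop-var}, for small $\mu$ the solution is $\delta_0$-close to a tower throughout its life.

For $i\le2$, we have
\[
|D^ig_0|\lesssim\big(\mu+\mathbf 1_{\{r\ge\sqrt\mu/2\}}\big)\Th\La_\mu.
\]
Hence $\langle g_0,\La_\mu\rangle=O(\mu)$, the scale given by \eqref{orth} is $\la_1(0)=\mu(1+O(\mu))$, and $g(0)$ obeys the same bounds as $g_0$. At $t=0$, it follows that
\[
Y\sim\mu^{-1/2},\qquad\cM\lesssim\int_0^\infty\Big\{p^2+(Dp)^2+\frac1{r^2}\sum_{i\le2}(D^ig)^2\Big\}dr\lesssim1.
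\]
So $\cF(0)\sim\mu^{-1/2}$, and \eqref{life} with $t_1=0$ gives $T\lesssim\mu^{1/2}\log^2\mu$.

Now fix a kink $\bar u$ with energy below $E_*+\epsilon/2$, vanishing on some interval $[0,r_0]$. Take $\mu$ so small that the data $(u_0,u_1)$ just constructed have energy below $E_*+\epsilon/2$, and that $\sqrt\mu<r_0$ and $T<r_0$. The pair $(u_0-\bar u,u_1)$ is admissible of degree zero, with energy below $2E_*+\epsilon$. Its solution agrees with that of $(u_0,u_1)$ on $\{r\le r_0-t\}$ for as long as both exist. By \eqref{cont} and \eqref{decay}, $u/r$ is unbounded in this region for the latter solution. Hence the former cannot be continued past the time $T$.
\end{proof}

\end{document}
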